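\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HS}{\mathcal{HS}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title[Stability of Lieb's Uncertainty Principle]{Sharp Stability of Lieb's Uncertainty Principle for Arbitrary Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of Lieb's inequalities for the short-time Fourier transform in which both signal and window are arbitrary, and may even be Hilbert--Schmidt operators. For every $1<p<\infty$, with the entropy inequality in the place of $p=2$, the deficit controls the squared distance to the pairs of Gaussians with a common shape. The exponent two and the range of $p$ are optimal. For $p>2$ the constant is independent of the dimension. As an application we obtain a quantum Darmois--Skitovich theorem whose error bound depends neither on the number of modes nor on the energy.
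\end{abstract}

\maketitle

\section{Introduction}
Among the uncertainty principles of time-frequency analysis, the inequality of Lieb \cite{lieb90} is one of the few with a known sharp constant. For the short-time Fourier transform (STFT) $V_gf(z)=\langle f,\pi(z)g\rangle$, where $\pi(x,\omega)g(t)=e^{2\pi i\omega\cdot t}g(t-x)$, it reads
\begin{align}\label{lieb}
    \int_{\R^{2d}}|V_gf(z)|^p\,dz\leq\Big(\frac2p\Big)^d\|f\|_{2}^p\|g\|_{2}^p,\qquad 2<p<\infty.
\end{align}
We refer to \cite{groch} for its role in the field, and recall two further results of \cite{lieb90}:
\begin{enumerate}
    \item Equality holds exactly when $f$ and $g$ are Gaussians with the same quadratic part.
    \item The inequality is reversed for $1\leq p<2$, and its derivative at $p=2$ is a sharp lower bound for the entropy of $|V_gf|^2$.
\end{enumerate}
The stability problem asks whether a pair which nearly attains equality is near an extremal pair, and at what rate.

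When the window is a fixed Gaussian the answer is known. The inequalities are then cases of the generalised Wehrl entropy bound \cite{lieb78,carlen91}, whose sharp stability was established by Frank, Nicola and Tilli \cite{fnt}, following the work of G\'omez, Guerra, Ramos and Tilli \cite{ggrt} on the Faber--Krahn inequality. These proofs use that the STFT is a weighted entire function, which is not so for a general window. Lieb's proof of \eqref{lieb} combines the sharp Hausdorff--Young and Young inequalities, and the near-extremisers of both have been described in fixed dimension by Christ \cite{christHY,christY}. To our knowledge, no stability estimate with a rate has been obtained for \eqref{lieb} with both functions varying.

In this work we solve this problem in the optimal range of exponents. We state the result for the operator STFT
\begin{align*}
    \mathfrak{V}_ST(z)=S^*\pi(z)^*T
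\end{align*}
of D\"orfler, Luef, McNulty and Skrettingland \cite{dlms}, where $S,T$ belong to the space $\HS$ of Hilbert--Schmidt operators on $L^2(\R^d)$. Rank-one operators return the usual STFT. The larger setting is also useful in the proof, since there the zeros of the transform can be removed by a small perturbation.

By a \textit{Gaussian of shape} $\Gamma$ we mean a function $c\exp(-\pi t\cdot\Gamma t+b\cdot t)$ of unit $L^2$ norm, where $b\in\mathbb{C}^d$ and $\Gamma$ is complex symmetric with positive definite real part.

\begin{definition}[Deficit and distance]
Let $\|S\|_{\HS}=\|T\|_{\HS}=1$, so that $Q=\|\mathfrak{V}_ST\|_{\HS}^2$ is a probability density bounded by $1$. With $s=p/2$ we set
\begin{align*}
    \delta_p(T,S)&=\frac{1}{1-s}\log\Big(s^d\int_{\R^{2d}}Q^s\,dz\Big),\qquad p\neq2,\\
    \delta_2(T,S)&=-\int_{\R^{2d}}Q\log Q\,dz-d,\\
    D(T,S)^2&=\inf\big(\|T-\varphi\otimes e\|_{\HS}^2+\|S-\psi\otimes e'\|_{\HS}^2\big),
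\end{align*}
where the infimum runs over Gaussians $\varphi,\psi$ of a common shape and unit vectors $e,e'\in L^2(\R^d)$.
\end{definition}

Thus $\delta_p$ is the R\'enyi entropy of $Q$ of order $s$, less that of $e^{-\pi|z|^2}$, and each of Lieb's inequalities says $\delta_p\geq0$. Our main result is the following.

\begin{theorem}\label{main}
For $1<p<\infty$ and $d\geq1$ there is $c>0$ such that
\begin{align*}
    \delta_p(T,S)\geq c\,D(T,S)^2
\end{align*}
whenever $\|S\|_{\HS}=\|T\|_{\HS}=1$. If $p>2$, then $c$ depends only on $p$.
\end{theorem}

The square cannot be replaced by a smaller power, and no power works at $p=1$ (Section \ref{sharp}). For functions we obtain in particular:

\begin{corollary}
For $2<p<\infty$ there is $c_p>0$ such that, for every $d$ and all unit vectors $f,g\in L^2(\R^d)$,
\begin{align*}
    \int_{\R^{2d}}|V_gf|^p\,dz\leq\Big(\frac2p\Big)^d\exp\Big(-c_p\inf_{\varphi,\psi}\big(\|f-\varphi\|_2^2+\|g-\psi\|_2^2\big)\Big),
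\end{align*}
the infimum being over Gaussians of a common shape.
\end{corollary}

The proof has a local and a global part. The local part is a second variation analysis in the manner of Bianchi and Egnell \cite{be}. For the global part we deform a pair continuously until it reaches the local regime. This strategy is due to Christ \cite{christRS}, and was used by Dolbeault, Esteban, Figalli, Frank and Loss \cite{deffl} to control the dependence on the dimension in the Sobolev inequality. Our deformation multiplies signal and window by narrowing Gaussians. It is a deterministic version of Eldan's stochastic localisation \cite{eldan}, a relative of which was applied to the stability of the entropy power inequality in \cite{em}. The main new ingredient is Proposition \ref{pde}, by which the deficit is a supersolution of a parabolic equation along this deformation.

\section{Preliminaries}
Throughout, $1<p<\infty$ unless stated otherwise, and
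\begin{align*}
    s=p/2,\qquad \sigma=2/p\in(0,2),\qquad\theta=1-\sigma\in(-1,1),\qquad\kappa=1-|\theta|>0.
\end{align*}

\subsection{Vector-Valued Ambiguity Functions}
Let $\cH=L^2(\R^d)$. An operator $T\in\HS$ with kernel $k_T$ is identified with the function $f\in L^2(\R^d;\cH)$ given by $f(t)=k_T(t,\cdot)$, and likewise $S$ with $g$. We write $|\cdot|$ for the norms of $\cH$ and $\HS$, and $\|\cdot\|$ for $L^2$ norms. The rank-one operator $a\otimes b$ is conjugate linear in $b$. Define
\begin{align*}
    A(f,g)(x,\omega)=\int_{\R^d}f(t+x/2)\otimes g(t-x/2)\,e^{-2\pi i\omega\cdot t}\,dt.
\end{align*}
The kernels of $A(f,g)(z)$ and $\mathfrak{V}_ST(z)$ differ by a transposition and a phase, so their norms agree. Moyal's identity \cite{dlms} and the Cauchy--Schwarz inequality give
\begin{align*}
    \|A(f,g)\|=\|f\|\|g\|,\qquad|A(f,g)(z)|\leq\|f\|\|g\|.
\end{align*}
In an orthonormal basis of $\cH$ we have $|A(f,g)|^2=\sum_{i,j}|V_{g_j}f_i|^2$. Hence \eqref{lieb} and the triangle inequality in $L^s$ yield
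\begin{align}\label{vlieb}
    s^d\int_{\R^{2d}}|A(f,g)|^p\,dz\leq\|f\|^p\|g\|^p,\qquad p>2.
\end{align}
From now on we write $\delta_p(f,g)$ and $D(f,g)$, and define these for all non-zero $f,g$ by first normalising. The function $D$ is continuous in the $L^2$ norm and satisfies $D\leq2$.

\subsection{Symmetries}\label{symm}
Both $\delta_p$ and $D$ are invariant under the following operations:
\begin{enumerate}
    \item applying time-frequency shifts, non-zero scalars, or unitaries of $\cH$ to $f$ and $g$ separately;
    \item applying one map $f\mapsto|\det B|^{1/2}e^{i\pi t\cdot Ct}f(Bt)$ to both $f$ and $g$, where $B$ is real and invertible and $C$ is real symmetric.
\end{enumerate}
Indeed, they permute the Gaussian pairs $(\varphi e,\psi e')$ of common shape, and they change $Q$ by a volume preserving affine substitution. Any such pair can be moved to $(\gamma e,\gamma e')$, where $\gamma(t)=2^{d/4}e^{-\pi|t|^2}$.

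\subsection{Hermite Functions}
The orthonormal Hermite functions $h_\alpha$ are generated by
\begin{align*}
    \gamma_a(t)=\gamma(t)e^{2\sqrt\pi\,a\cdot t-a\cdot a/2}=\sum_\alpha\frac{a^\alpha}{\sqrt{\alpha!}}h_\alpha(t),\qquad a\in\mathbb{C}^d.
\end{align*}
Put $V_0(z)=e^{-\pi|z|^2/2}$ and $\zeta=\sqrt\pi(x-i\omega)$. For scalar functions, a Gaussian integral gives
\begin{align}\label{gen}
    A(\gamma_a,\gamma_b)=V_0\exp\big(a\cdot\zeta-\bar b\cdot\bar\zeta+a\cdot\bar b\big).
\end{align}
Let $\nu$ be the probability measure $s^dV_0^p\,dz$. The $\nu$-integral of the exponential in \eqref{gen} is $\exp(\theta\,a\cdot\bar b)$. Comparing coefficients, we find
\begin{align}\label{mehler}
    s^d\int_{\R^{2d}}V_0^{p-1}A(h_\alpha,h_\beta)\,dz=
    \begin{cases}\theta^{|\alpha|},&\alpha=\beta,\\0,&\alpha\neq\beta.\end{cases}
\end{align}
For $u=\sum_\alpha h_\alpha u_\alpha$ with $u_\alpha\in\cH$, we denote by $u_k=\sum_{|\alpha|=k}h_\alpha u_\alpha$ the part of degree $k$.

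\section{Stability Near the Gaussian Pairs}\label{localsec}
The aim of this section is the local form of Theorem \ref{main}.

\begin{proposition}\label{local}
There is $\varepsilon_0>0$ such that $D(f,g)\leq\varepsilon_0$ implies $\delta_p(f,g)\geq\frac\kappa4D(f,g)^2$. The number $\varepsilon_0$ depends only on $p$ and $d$, and only on $p$ if $p>2$.
\end{proposition}

\subsection{A Normal Form}
Given unit vectors $e,e'\in\cH$, we use the notation $u^\parallel(t)=\langle u(t),e\rangle$ for perturbations of the signal and $w^\parallel(t)=\langle w(t),e'\rangle$ for perturbations of the window.

\begin{lemma}\label{normal}
If $D=D(f,g)<1/2$, then up to the symmetries of Section \ref{symm} we have $f=\gamma e+u$ and $g=\gamma e'+w$, where
\begin{align}\label{orth}
    u_0=w_0=0,\qquad u_1^\parallel=w_1^\parallel=0,\qquad\re\langle u_2^\parallel,w_2^\parallel\rangle\leq0.
\end{align}
Moreover $\varepsilon^2:=\|u\|^2+\|w\|^2$ satisfies $D^2\leq\varepsilon^2\leq2D^2$.
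\end{lemma}
\begin{proof}
Let $\|f\|=\|g\|=1$. After optimising over $e$ and $e'$, computing $D$ amounts to maximising $|\int f\bar\varphi|+|\int g\bar\psi|$. Along a maximising sequence both terms eventually exceed $1/2$.

For two Gaussians, $|\langle\varphi,\varphi'\rangle|^2$ is the inner product of their Wigner distributions. This is a centred normal density, whose covariance is the sum of the two covariances, evaluated at the difference of the centres. As the Gaussians span a dense subspace, $\varphi$ tends weakly to zero if its centre or covariance tends to infinity. In that case $\int f\bar\varphi\to0$, because Hilbert--Schmidt operators are compact. The covariances have fixed determinant, so a maximising sequence is relatively compact and the maximum is attained. We may assume it is attained at $\varphi=\psi=\gamma$. Then
\begin{align*}
    f=c(\gamma e+u),\qquad g=c'(\gamma e'+w),\qquad u_0=w_0=0,
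\end{align*}
with $c,c'>0$ and $D^2=2(1-c)+2(1-c')$.

Let $q$ be a complex polynomial of degree at most two. If $\varphi$ is the normalisation of $e^{\tau q}\gamma$, the derivative of $\re\langle f,\varphi e\rangle$ at $\tau=0$ is $c\re\langle u^\parallel,q\gamma\rangle$. Linear $q$ may be used for $\varphi$ and $\psi$ separately, and quadratic $q$ for both at once. Hence $u_1^\parallel=w_1^\parallel=0$ and $cu_2^\parallel+c'w_2^\parallel=0$, which gives \eqref{orth}. Finally $c\geq7/8$, so $\|u\|^2=(1-c)(1+c)/c^2$ lies between $2(1-c)$ and $4(1-c)$, and similarly for $w$.
\end{proof}

\subsection{The Second Variation}
Let $f,g$ be as in Lemma \ref{normal}. Put $E_0=e\otimes e'$, write $Y^\parallel=\langle Y,E_0\rangle$ for $Y\in\HS$, and let $\varepsilon_k^2=\|u_k\|^2+\|w_k\|^2$. By \eqref{gen},
\begin{align*}
    A(f,g)=V_0(E_0+r+X),\qquad V_0r=A(u,\gamma e')+A(\gamma e,w),\qquad V_0X=A(u,w),
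\end{align*}
where $r=\sum_{k\geq1}r_k$ and
\begin{align*}
    r_k=\sum_{|\alpha|=k}\frac{1}{\sqrt{\alpha!}}\Big(\zeta^\alpha\,u_\alpha\otimes e'+(-1)^k\bar\zeta^\alpha\,e\otimes w_\alpha\Big).
\end{align*}
Under the rotations $\zeta\mapsto e^{i\phi}\zeta$, the term $r_k$ has the frequencies $\pm k$. Consequently the $r_k$ are mutually orthogonal for the integral of any real quadratic form whose coefficients depend only on $|z|$. Since $\int|\zeta^\alpha|^2d\nu=\sigma^{|\alpha|}\alpha!$, we have
\begin{align}\label{moments}
    \int|r_k|^2d\nu=\sigma^k\varepsilon_k^2,\qquad\int(\re r_k^\parallel)^2d\nu=\frac{\sigma^k}{2}\|u_k^\parallel+(-1)^kw_k^\parallel\|^2.
\end{align}
As $V_0^{p-1}\in L^2$, equation \eqref{mehler} and Moyal's identity give
\begin{align}\label{means}
    \int r^\parallel d\nu=0,\qquad\int X^\parallel d\nu=\sum_{k\geq1}\theta^k\langle u_k^\parallel,w_k^\parallel\rangle.
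\end{align}
We will see that the second variation of $\delta_p$ is $\sum_{k\geq1}\cQ_k$, where
\begin{align*}
    \cQ_k=(1+\sigma+\dots+\sigma^{k-1})\varepsilon_k^2-\sigma^{k-1}\|u_k^\parallel+(-1)^kw_k^\parallel\|^2-2\theta^{k-1}\re\langle u_k^\parallel,w_k^\parallel\rangle
\end{align*}
and $\theta^0=1$. For $p\neq2$, by \eqref{moments} and $(s-1)\sigma=\theta$, this can be written as
\begin{align}\label{Qk}
    \theta\cQ_k=\varepsilon_k^2-\int\big(|r_k|^2+2(s-1)(\re r_k^\parallel)^2\big)d\nu-2\theta^k\re\langle u_k^\parallel,w_k^\parallel\rangle.
\end{align}

\begin{lemma}[Spectral gap]\label{gap}
Under \eqref{orth} we have $\cQ_k\geq\kappa\varepsilon_k^2$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Put $j=k-1$. Expanding the square and using $\|u_k^\parallel\|^2+\|w_k^\parallel\|^2\leq\varepsilon_k^2$, we obtain
\begin{align*}
    \cQ_k\geq(1+\sigma+\dots+\sigma^{j-1})\varepsilon_k^2-2(-1)^k\big(\sigma^j-(-\theta)^j\big)\re\langle u_k^\parallel,w_k^\parallel\rangle.
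\end{align*}
For $k=2$ this is at least $\varepsilon_2^2$ by \eqref{orth}. For $k=1$, \eqref{orth} gives $\cQ_1=\varepsilon_1^2$ directly. Since $\sigma+\theta=1$, we have $\sigma^j-(-\theta)^j=\sum_{i=0}^{j-1}\sigma^{j-1-i}(-\theta)^i$. For $j\geq2$ it follows that
\begin{align*}
    \cQ_k\geq\varepsilon_k^2\sum_{i=0}^{j-1}\sigma^{j-1-i}(1-|\theta|^i)\geq(1-|\theta|^{j-1})\varepsilon_k^2\geq\kappa\varepsilon_k^2.
\end{align*}
\end{proof}

By Lemma \ref{normal}, Proposition \ref{local} follows once we show $\delta_p\geq\kappa\varepsilon^2/4$ for small $\varepsilon$. We write $N=\|f\|^2\|g\|^2=1+\varepsilon^2+O(\varepsilon^4)$.

\subsection{The $p>2$ Case}
In this subsection $C_p$ denotes constants depending only on $p$. Let $q=\min(p,3)>2$. For all $Y\in\HS$,
\begin{align*}
    |E_0+Y|^p\leq1+p\re Y^\parallel+s|Y|^2+2s(s-1)(\re Y^\parallel)^2+C_p(|Y|^q+|Y|^p).
\end{align*}
For $|Y|\leq1/4$ this is Taylor's formula for $(1+2\re Y^\parallel+|Y|^2)^s$, and otherwise each term is at most $C_p|Y|^p$ in modulus. By \eqref{vlieb},
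\begin{align*}
    \|r\|_{L^p(\nu)}\leq\|u\|+\|w\|\leq2\varepsilon,\qquad\|X\|_{L^p(\nu)}\leq\|u\|\|w\|\leq\varepsilon^2,
\end{align*}
and the same bounds hold in $L^2(\nu)$ and $L^q(\nu)$. We take $Y=r+X$, integrate, and use $\log x\leq x-1$ together with \eqref{means} and \eqref{Qk}:
\begin{align*}
    (s-1)\delta_p&=s\log N-\log\int|E_0+r+X|^pd\nu\\
    &\geq s\varepsilon^2-s\int\big(2\re X^\parallel+|r|^2+2(s-1)(\re r^\parallel)^2\big)d\nu-C_p\varepsilon^q\\
    &=(s-1)\sum_{k\geq1}\cQ_k-C_p\varepsilon^q.
\end{align*}
Lemma \ref{gap} gives $\delta_p\geq\kappa\varepsilon^2-C_p\varepsilon^q$, which proves Proposition \ref{local} for $p>2$.

\subsection{The $1<p\leq2$ Case}
Now the second variation is an unbounded form, and we have to truncate it. Constants may depend on $p$ and $d$, and all estimates are uniform in $u$ and $w$.

On the real Hilbert space $\HS$ let $G(v)=|v|^p$ if $p<2$, and $G(v)=-|v|^2\log|v|^2$ if $p=2$. With $I=\int G(A(f,g))\,dz$ we have $\delta_p=J(I,N)$, where respectively
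\begin{align*}
    J(I,N)=\frac{\log(s^dI)-s\log N}{1-s}\qquad\text{or}\qquad J(I,N)=\frac IN+\log N-d.
\end{align*}
In both cases $J$ is smooth, increases with $I$, and vanishes at $(I_0,1)$, where $I_0=\int G(V_0E_0)\,dz$. Its gradient $(j_1,j_2)$ at this point is $(s^d,-s)/(1-s)$ or $(1,1-d)$.

Let $R_k=V_0r_k$ and $R=V_0(r+X)$. Then
\begin{align*}
    \|V_0r\|=\varepsilon,\qquad\|V_0X\|\leq\varepsilon^2,\qquad\sup_z|R(z)|\leq3\varepsilon.
\end{align*}
By \eqref{means} we have $\int G'(V_0E_0)[R]\,dz=\sum_k\ell_k$, where $\ell_k=ps^{-d}\theta^k\re\langle u_k^\parallel,w_k^\parallel\rangle$ for $p<2$. For $p=2$ we apply $-\partial_s$ at $s=1$ to this identity, and find $\ell_k=0$ for all $k$, by \eqref{orth}. In either case $|\ell_k|\leq C_0\varepsilon_k^2$.

Let $q_z(Y)=\frac12G''(V_0(z)E_0)[Y,Y]$, that is,
\begin{align*}
    q_z(Y)=\begin{cases}sV_0^{p-2}\big(|Y|^2+2(s-1)(\re Y^\parallel)^2\big),&p<2,\\
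    (\pi|z|^2-1)|Y|^2-2(\re Y^\parallel)^2,&p=2.\end{cases}
\end{align*}
We then have
\begin{align}\label{Qk2}
    \cQ_k=j_1\Big(\ell_k+\int q_z(R_k)\,dz\Big)+j_2\varepsilon_k^2.
\end{align}
For $p<2$ this is \eqref{Qk}. For $p=2$ it follows from \eqref{moments} and $\int\pi|z|^2|R_k|^2dz=(k+d)\varepsilon_k^2$.

For $v\neq0$, the quantity $\frac12G''(v)[Y,Y]$ is at least $s(p-1)|v|^{p-2}|Y|^2$ if $p<2$, and at least $(-\log|v|^2-3)|Y|^2$ if $p=2$. Fix $M>0$ with $j_1(M/2-C_0)+j_2\geq1$. Choose $t_0>0$ such that
\begin{align}\label{convex}
    \tfrac12G''(v)[Y,Y]\geq M|Y|^2\qquad\text{for }0<|v|\leq2t_0,
\end{align}
and choose $L_0$ such that $V_0\leq t_0$ for $|z|\geq L_0$. For $L\geq L_0$ put $q^L_z=q_z$ when $|z|\leq L$, and $q_z^L(Y)=M|Y|^2$ otherwise. Let $\cQ_k^L$ be the right side of \eqref{Qk2} with $q^L_z$ in place of $q_z$.

The form $q^L_z$ is at least $-3|Y|^2$ everywhere, and at least $M|Y|^2$ for $|z|\geq L_0$. Furthermore
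\begin{align*}
    \int_{|z|\leq L_0}|R_k|^2dz=\varepsilon_k^2\int_0^{\pi L_0^2}\frac{t^{k+d-1}e^{-t}}{(k+d-1)!}\,dt,
\end{align*}
and the last integral tends to zero as $k\to\infty$. So there is $k_0$, independent of $L$, such that $\int q_z^L(R_k)\,dz\geq M\varepsilon_k^2/2$, and hence $\cQ_k^L\geq\varepsilon_k^2$, for $k>k_0$. For $k\leq k_0$ we use $|R_k|\leq2\varepsilon_k|\zeta|^kV_0$ to fix $L$ so large that $\cQ_k^L\geq\cQ_k-\kappa\varepsilon_k^2/2$. By Lemma \ref{gap},
\begin{align*}
    \sum_{k\geq1}\cQ_k^L\geq\frac\kappa2\varepsilon^2.
\end{align*}

The derivative of $G$ is absolutely continuous along segments, also through the origin, so Taylor's formula with integral remainder applies. For $3\varepsilon\leq t_0$ it gives
\begin{align*}
    G(V_0E_0+R)\geq G(V_0E_0)+G'(V_0E_0)[R]+q^L_z(R)-o(1)|R|^2,
\end{align*}
uniformly in $z$ as $\varepsilon\to0$. Here we use \eqref{convex} for $|z|>L$, and the uniform continuity of $G''$ on annuli for $|z|\leq L$. The forms $q_z^L$ are uniformly bounded, so replacing $R$ by $V_0r$ in $\int q^L_z(R)\,dz$ costs $O(\varepsilon^3)$. By orthogonality,
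\begin{align*}
    I\geq I_0+\sum_{k\geq1}\Big(\ell_k+\int q_z^L(R_k)\,dz\Big)-o(\varepsilon^2).
\end{align*}
The right side is $I_0+O(\varepsilon^2)$. Using the monotonicity of $J$ and expanding it at $(I_0,1)$, we conclude that $\delta_p\geq\sum_k\cQ_k^L-o(\varepsilon^2)\geq\kappa\varepsilon^2/4$ for small $\varepsilon$. This completes the proof of Proposition \ref{local}.

\section{A Maximum Principle for the Deficit}\label{globalsec}
We now show that the deficit is no smaller far from the Gaussian pairs than it is at distance $\varepsilon_0$ from them. No constant is lost in this step.

\subsection{Regular Pairs}
\begin{definition}
A polynomial $P:\R^d\to\cH$ is \textit{regular} if $|P(t)|\geq c(1+|t|)^{\deg P}$ for some $c>0$, and $\langle P(t),v\rangle$ is a non-zero constant for some $v\in\cH$.
\end{definition}
A regular polynomial with one-dimensional range is constant. With vector values, on the other hand, there are many:

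\begin{lemma}\label{approx}
If $\delta_p(f,g)<\infty$, there are regular $P_{1,n},P_{2,n}$ such that $P_{1,n}\gamma\to f$ and $P_{2,n}\gamma\to g$ in $L^2$, and $\delta_p(P_{1,n}\gamma,P_{2,n}\gamma)\to\delta_p(f,g)$.
\end{lemma}
\begin{proof}
Let $\|f\|=\|g\|=1$. We first reduce to Schwartz functions. Put $k_n(z)=n^{d}e^{-\pi n|z|^2}$ and $K_n=\int k_n(z)\pi(z)\,dz$. This operator is a Gaussian convolution followed by a Gaussian multiplication. It maps $L^2(\R^d;\cH)$ into $\mathcal{S}(\R^d;\cH)$, and $K_n$ tends strongly to the identity. Therefore $A_n=A(K_nf,K_ng)$ tends to $A=A(f,g)$ uniformly and in $L^2$. For $p>2$ this already gives convergence of $\delta_p$.

For $p\leq2$ let $\Theta(t)=t^p$, or $\Theta(t)=t^2(3-\log t^2)$ if $p=2$. This function is convex and increasing on $[0,1]$, and $\Theta(|A|)$ is integrable. Since $|A(\pi(z')f,\pi(z'')g)(z)|=|A(z-z'+z'')|$, Jensen's inequality gives
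\begin{align*}
    0\leq G(A_n)\leq\Theta(|A_n|)\leq k_n*k_n*\Theta(|A|).
\end{align*}
The right side converges in $L^1$, so $\int G(A_n)\,dz\to\int G(A)\,dz$ by the generalised dominated convergence theorem. Again $\delta_p$ converges.

If $f,g$ converge in $\mathcal{S}(\R^d;\cH)$, then $A(f,g)$ converges with uniform rapid decay, and so $\delta_p$ converges. Finite Hermite expansions $P\gamma$ are dense in $\mathcal{S}(\R^d;\cH)$. Finally, choose orthonormal vectors $v_\alpha\in\cH$ which are orthogonal to all coefficients of $P$. Then $P+\eta\sum_{|\alpha|\leq\deg P}t^\alpha v_\alpha$ is regular for each $\eta>0$, and we let $\eta\to0$.
\end{proof}

\subsection{The Differential Identity}
For regular $P_1,P_2$, for $\tau>0$ and for $y,y'\in\R^d$, we define
\begin{align*}
    f_{\tau,y}(t)=P_1(t)e^{y\cdot t/2-\tau|t|^2/4},\qquad g_{\tau,y'}(t)=P_2(t)e^{y'\cdot t/2-\tau|t|^2/4}.
\end{align*}
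We write $\nabla$ for the gradient in $(y,y')$. In the coordinates $m=(y+y')/2$ and $n=(y-y')/4$, consider the elliptic operator
\begin{align*}
    \cL=\frac{p-1}{2p}\Delta_m+\frac1{8p}\Delta_n.
\end{align*}
On functions of $y$ alone it acts as $\frac12\Delta_y$, and likewise for $y'$.

\begin{proposition}\label{pde}
The function $\delta(\tau,y,y')=\delta_p(f_{\tau,y},g_{\tau,y'})$ is smooth, and there is a smooth vector field $b$ such that
\begin{align*}
    \partial_\tau\delta+\cL\delta+b\cdot\nabla\delta\leq0.
\end{align*}
\end{proposition}
\begin{proof}
We have $A:=A(f_{\tau,y},g_{\tau,y'})=e^{n\cdot x-\tau|x|^2/8}\,U$, where
\begin{align*}
    U=\int_{\R^d}P_1(t+x/2)\otimes P_2(t-x/2)\,e^{\xi\cdot t-\tau|t|^2/2}\,dt,\qquad\xi=m-2\pi i\omega.
\end{align*}
The function $U$ is $(2\pi/\tau)^{d/2}e^{\xi\cdot\xi/(2\tau)}$ times a polynomial in $(x,\xi,1/\tau)$. By regularity, one component of this polynomial is a non-zero constant. Hence $F=\log|U|$ is smooth, all its derivatives grow at most polynomially in $(x,\omega)$, and $|A|$ has Gaussian decay, locally uniformly in the parameters. This justifies the differentiations and the integration by parts below. It also shows that
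\begin{align*}
    \Lambda=\frac1p\log\int_{\R^{2d}}|A|^p\,dz
\end{align*}
is jointly smooth in $(p,\tau,y,y')$. We denote by $\E$ the expectation for the probability density proportional to $|A|^p$, and put $\Var\alpha=\E|\alpha|^2-|\E\alpha|^2$ for a random vector $\alpha$.

Write $U_j=\partial_{m_j}U$. Then $\partial_{\omega_j}U=-2\pi iU_j$ and $\partial_\tau U=-\frac12\Delta_mU$. Define real functions $\alpha_j,\beta_j,\rho,\chi$ by
\begin{align*}
    \alpha_j+i\beta_j=\frac{\langle U_j,U\rangle}{|U|^2},\qquad\rho=\sum_j\frac{|U_j|^2}{|U|^2}-|\alpha|^2-|\beta|^2,\qquad\chi=\frac{\re\langle\Delta_mU,U\rangle}{|U|^2}.
\end{align*}
By the Cauchy--Schwarz inequality $\rho\geq0$. Differentiation gives $\nabla_mF=\alpha$, $\nabla_\omega F=2\pi\beta$, $\partial_\tau F=-\chi/2$, and
\begin{align*}
    \Delta_mF=\chi+\rho+|\beta|^2-|\alpha|^2,\qquad\frac{1}{4\pi^2}\Delta_\omega F=-\chi+\rho+|\alpha|^2-|\beta|^2.
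\end{align*}
Integration by parts in $\omega$ shows that $\E\Delta_\omega F=-p\,\E|\nabla_\omega F|^2=-4\pi^2p\,\E|\beta|^2$. Therefore
\begin{align*}
    \E\chi=\E\rho+\E|\alpha|^2+(p-1)\E|\beta|^2,\qquad\E\Delta_mF=2\E\rho+p\,\E|\beta|^2.
\end{align*}
We can now compute the derivatives of $\Lambda$:
\begin{align*}
    \partial_\tau\Lambda&=-\tfrac18\E|x|^2-\tfrac12\big(\E\rho+\E|\alpha|^2+(p-1)\E|\beta|^2\big),\\
    \Delta_m\Lambda&=p\Var\alpha+2\E\rho+p\,\E|\beta|^2,\\
    \Delta_n\Lambda&=p\Var x,\\
    |\nabla\Lambda|^2&=\tfrac12|\nabla_m\Lambda|^2+\tfrac18|\nabla_n\Lambda|^2=\tfrac12|\E\alpha|^2+\tfrac18|\E x|^2.
\end{align*}
The coefficients of $\cL$ are chosen so that the terms in $x$ and $\beta$ cancel, and we are left with
\begin{align}\label{lambdaeq}
    \partial_\tau\Lambda+\cL\Lambda+|\nabla\Lambda|^2=\frac{p-2}{2p}\big(p\Var\alpha+\E\rho\big).
\end{align}

On the other hand, $Z=\|f_{\tau,y}\|^2$ solves $\partial_\tau Z+\frac12\Delta_yZ=0$, and similarly for $g_{\tau,y'}$. It follows that $\Xi=\log\|f_{\tau,y}\|+\log\|g_{\tau,y'}\|$ satisfies
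\begin{align*}
    \partial_\tau\Xi+\cL\Xi+|\nabla\Xi|^2=0.
\end{align*}
For $p\neq2$ we have $\delta=-\frac{2p}{p-2}(\Lambda-\Xi)-\frac{d\log s}{s-1}$. Subtracting the last equation from \eqref{lambdaeq}, we obtain
\begin{align*}
    \partial_\tau\delta+\cL\delta+\nabla(\Lambda+\Xi)\cdot\nabla\delta=-p\Var\alpha-\E\rho\leq0.
\end{align*}
At $p=2$ we have $\Lambda=\Xi$ by Moyal's identity. So $\delta$ extends smoothly across $p=2$, with value $\delta_2$ there, and the identity persists by continuity.
\end{proof}

\subsection{From Local to Global Stability}
\begin{proposition}\label{global}
Let $\varepsilon_0>0$ and $\mu\in\R$. If $\delta_p\geq\mu$ for all pairs with $D=\varepsilon_0$, then $\delta_p\geq\mu$ for all pairs with $D\geq\varepsilon_0$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{approx} there are regular $P_1,P_2$ such that $(P_1\gamma,P_2\gamma)$ has $D>\varepsilon_0$ and $\delta_p<\mu$. Up to scalars, this is the pair $(f_{\tau,y},g_{\tau,y'})$ at $\tau=\tau_0:=4\pi$ and $y=y'=0$.

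We first examine large values of the parameters. For regular $P$ and $\tau\geq\tau_0$ put
\begin{align*}
    P^{\tau,y}(t)=\frac{P\big(y/\tau+\sqrt{\tau_0/\tau}\;t\big)}{|P(y/\tau)|}.
\end{align*}
Separate translations and a common dilation carry $(f_{\tau,y},g_{\tau,y'})$ to multiples of $(P_1^{\tau,y}\gamma,P_2^{\tau,y'}\gamma)$, so these pairs have the same $D$ and $\delta_p$. Regularity gives $|\partial^\alpha P(t)|\leq C|P(t)|(1+|t|)^{-|\alpha|}$. Thus $P^{\tau,y}(0)$ is a unit vector, and every other coefficient of $P^{\tau,y}$ has norm at most
\begin{align}\label{decay}
    \frac{C\sqrt{\tau_0/\tau}}{1+|y|/\tau}.
\end{align}
All these polynomials lie in a fixed finite-dimensional space, on whose non-zero elements $D$ and $\delta_p$ are continuous.

Fix a unit vector $e\in\cH$, and consider the four pairs of regular polynomials
\begin{align*}
    (P_1,P_2),\qquad(e,P_2),\qquad(P_1,e),\qquad(e,e).
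\end{align*}
By \eqref{decay} there is $\tau_1>\tau_0$ such that $D<\varepsilon_0$ at $\tau=\tau_1$, for all four pairs and all $y,y'$. Choose $\eta>0$ with $\delta_p(P_1\gamma,P_2\gamma)+\eta(\tau_1-\tau_0)<\mu$. We minimise
\begin{align*}
    \Phi=\delta(\tau,y,y')+\eta(\tau_1-\tau)
\end{align*}
over the four pairs and all $(\tau,y,y')\in[\tau_0,\tau_1]\times\R^{2d}$ at which $D\geq\varepsilon_0$. The infimum is less than $\mu$.

The infimum is attained. Indeed, along a subsequence of a minimising sequence the pair is fixed, $\tau$ converges, and each of $y,y'$ converges or tends to infinity. If $y\to\infty$, then by \eqref{decay} the first rescaled polynomial converges, along a further subsequence, to a constant unit vector. Up to a unitary of $\cH$, this limit is obtained by taking $e$ as the first polynomial and $y=0$. The same applies to $y'$, and continuity provides a minimiser.

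At the minimiser $\delta\leq\Phi<\mu$. By hypothesis this forces $D>\varepsilon_0$, and also $\tau<\tau_1$. We may therefore vary $(y,y')$ freely and increase $\tau$, which gives
\begin{align*}
    \nabla\delta=0,\qquad\cL\delta\geq0,\qquad\partial_\tau\delta\geq\eta.
\end{align*}
This contradicts Proposition \ref{pde}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\varepsilon_0\leq1$ from Proposition \ref{local}. If $D\leq\varepsilon_0$, then $\delta_p\geq\kappa D^2/4$. If $D\geq\varepsilon_0$, then $\delta_p\geq\kappa\varepsilon_0^2/4$ by Proposition \ref{global}. Since $D\leq2$, the theorem holds with $c=\kappa\varepsilon_0^2/16$, which depends only on $p$ when $p>2$.
\end{proof}

\section{Sharpness and an Application}\label{sharp}
\subsection{Optimality of the Exponent and the Range}
Both of the following examples use scalar functions only.

\begin{example}
Let $f=\gamma$, and let $g$ be the normalised dilation of $\gamma$ by $e^\varepsilon$ in the first variable. Then $Q$ is a normal density whose covariance determinant is $\cosh^2\varepsilon$ times that of $e^{-\pi|z|^2}$. Hence $\delta_p=\log\cosh\varepsilon\leq\varepsilon^2/2$ for every $p$. The two shapes differ to first order in $\varepsilon$, so $D\asymp|\varepsilon|$ for small $\varepsilon$. The exponent in Theorem \ref{main} is therefore optimal.
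\end{example}

\begin{example}
Let $f=g=\gamma+\varepsilon h_\alpha$ with $\alpha=(4,0,\dots,0)$ and small $\varepsilon>0$. As $h_\alpha$ is orthogonal to the tangent space of the Gaussians at $\gamma$, we have $D\asymp\varepsilon$. By \eqref{gen}, $A(f,f)/V_0$ is a real polynomial which is positive for $|z|\leq c\varepsilon^{-1/4}$. Formula \eqref{mehler} also holds at $p=1$, where it gives $\int A(f,f)\,dz=2^d\|f\|^2$. Consequently $\delta_1=O(\exp(-c'\varepsilon^{-1/2}))$, and $\delta_1$ controls no power of $D$. At the other endpoint, $\|V_ff\|_\infty=\|f\|^2$ for every $f$, so there is no stability at all.
\end{example}

\subsection{A Stable Quantum Darmois--Skitovich Theorem}
Let $\rho_1,\rho_2$ be density operators on $L^2(\R^d)$, with Wigner distributions $W_1,W_2$. When they are combined on a balanced beam splitter, the state $\rho_{\mathrm{out}}$ in the difference port has Wigner distribution
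\begin{align*}
    W_{\mathrm{out}}(z)=2^d\int_{\R^{2d}}W_1(z')W_2(z'-\sqrt2z)\,dz'.
\end{align*}
The quantum Darmois--Skitovich theorem says that only Gaussian inputs of equal covariance give uncorrelated outputs. A stable version, with constants depending on moments and on the number of modes, is due to Cuesta \cite{cuesta}. For a nearly pure output, both dependences can be removed.

\begin{corollary}
There is an absolute constant $C$ such that, for every $d$ and all density operators $\rho_1,\rho_2$ on $L^2(\R^d)$,
\begin{align*}
    \inf_{\varphi,\psi}\big(\|\rho_1-\varphi\otimes\varphi\|_{\mathcal{S}^1}^2+\|\rho_2-\psi\otimes\psi\|_{\mathcal{S}^1}^2\big)\leq C\big(1-\tr\rho_{\mathrm{out}}^2\big),
\end{align*}
where $\|\cdot\|_{\mathcal{S}^1}$ is the trace norm and $\varphi,\psi$ are Gaussians of a common shape.
\end{corollary}
\begin{proof}
Take $T=\rho_1^{1/2}$ and $S=\rho_2^{1/2}$. Then $Q(z)=\tr(\rho_1\pi(z)\rho_2\pi(z)^*)$ is an operator convolution in the sense of Werner \cite{werner}, and equals $\int W_1(z')W_2(z'-z)\,dz'$. Thus
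\begin{align*}
    \tr\rho_{\mathrm{out}}^2=\int W_{\mathrm{out}}^2\,dz=2^d\int Q^2\,dz=e^{-\delta_4(T,S)}.
\end{align*}
By Theorem \ref{main} and $D\leq2$, we have $1-\tr\rho_{\mathrm{out}}^2\geq1-e^{-cD^2}\geq c'D^2$ with absolute constants $c,c'>0$. It remains to note that $\|TT^*-\varphi\otimes\varphi\|_{\mathcal{S}^1}\leq2\|T-\varphi\otimes e\|_{\HS}$, and similarly for $S$.
\end{proof}

\section{Final Remarks}
We have shown that Lieb's inequalities are quadratically stable in signal and window together, for functions as well as operators. Near the Gaussian pairs this comes from the spectral gap $1-|1-2/p|$, which is the same in every dimension (Section \ref{localsec}). Away from them, a parabolic maximum principle transfers the local bound without loss (Section \ref{globalsec}). The dimension enters only through the truncation used for $1<p\leq2$. We have not determined whether the constant can be made independent of $d$ in that range, which includes the entropy inequality. By Proposition \ref{global}, it would be enough to do so in a neighbourhood of fixed radius of the Gaussian pairs.

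\end{document}
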